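\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Uniform stability of fractional Sobolev inequalities]{A uniform lower bound and the exact asymptotic constant for the stability of fractional Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C_{n,s}$ be the best constant in the stability inequality
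$$\|(-\Delta)^{s/2}U\|_2^2-\mathcal S_{s,n}\|U\|_{\frac{2n}{n-2s}}^2\ge C_{n,s}\,d^2(U,\mathcal M_s).$$
We prove that $C_{n,s}\ge s/(8n)$ for every $n\ge1$ and every $0<s<n/2$. This matches the known upper bound $(4\log2)s/n$ up to a numerical factor. We also prove that $nC_{n,s}/s\to4\kappa$ as $n\to\infty$ and $s/n\to0$, where $\kappa$ is the best dimension-free stability constant of the Gaussian log-Sobolev inequality, and we show that $\kappa\ge5/16$. As applications, we find the order of the stability constant of the Hardy-Littlewood-Sobolev inequality in the whole range of parameters, and a numerical stability constant for the log-Sobolev inequality on the sphere.
\end{abstract}
\maketitle

\section{Introduction}

For $n\ge1$ and $0<s<n/2$, every real $U\in\dot H^s(\R^n)$ satisfies the Sobolev inequality
\begin{equation}\label{sob}
\|(-\Delta)^{s/2}U\|_2^2\ge\mathcal S_{s,n}\|U\|_{\frac{2n}{n-2s}}^2,\qquad
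\mathcal S_{s,n}=\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2-s)}|\Sn|^{2s/n}.
\end{equation}
Equality holds exactly on the set $\mathcal M_s$ of multiples, translates and dilates of $(1+|x|^2)^{-\frac{n-2s}2}$. This is due to Aubin \cite{Au} and Talenti \cite{Ta} for $s=1$ and to Lieb \cite{Li} in general. Lieb worked with the dual Hardy-Littlewood-Sobolev (HLS) inequality
\begin{equation}\label{hls}
\|G\|_{\frac{2n}{n+2s}}^2\ge\mathcal S_{s,n}\|(-\Delta)^{-s/2}G\|_2^2,
\end{equation}
whose optimizers form the set $\mathcal M_{HLS}=(-\Delta)^s\mathcal M_s$. Both inequalities can be moved to the sphere $\Sn$ by stereographic projection \cite{Be1993}.

Two log-Sobolev inequalities arise as limits, when $s\to0$ and when $n\to\infty$. Let $\gamma$ be the standard Gaussian measure on $\R^N$. For a probability measure, write $\Ent(f^2)=\int f^2\log(f^2/\int f^2)$.

\medskip
\noindent\textbf{Theorem A} (Beckner \cite{Be1997}, Gross \cite{Gr}).
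{\it For $u\in L^2(\Sn)$ with finite double integral below, and for $F\in H^1(\gamma)$, the deficits
\begin{align*}
LS(u)&=\iint_{\Sn\times\Sn}\frac{|u(\omega)-u(\omega')|^2}{|\omega-\omega'|^n}\,d\omega d\omega'-\frac{4\pi^{n/2}}{n\Gamma(\frac n2)}\int_{\Sn}u^2\log\frac{u^2|\Sn|}{\|u\|_2^2}\,d\omega,\\
\delta(F)&=\int_{\R^N}|\nabla F|^2\,d\gamma-\frac12\Ent_\gamma(F^2)
\end{align*}
are nonnegative. They vanish on $M=\{c(1-\xi\cdot\omega)^{-n/2}:c\in\R,\ |\xi|<1\}$ and on $\{ce^{a\cdot x}:c\in\R,\ a\in\R^N\}$ respectively.}
\medskip

Brezis and Lieb \cite{BrLi} asked whether the deficit in \eqref{sob} controls the distance to $\mathcal M_s$. Bianchi and Egnell \cite{BiEg} proved that it does for $s=1$. After the works \cite{LuWe,BaWeWi} on higher orders, Chen, Frank and Weth \cite{ChFrWe} showed for all $0<s<n/2$ that the best constant in
\begin{equation}\label{BE}
\|(-\Delta)^{s/2}U\|_2^2-\mathcal S_{s,n}\|U\|_{\frac{2n}{n-2s}}^2\ge C_{n,s}\inf_{V\in\mathcal M_s}\|(-\Delta)^{s/2}(U-V)\|_2^2
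\end{equation}
is positive. Small perturbations of an optimizer \cite{ChFrWe} and sums of two distant optimizers (K\"onig \cite{Ko}) give
\begin{equation}\label{upper}
C_{n,s}\le\min\Big\{\frac{4s}{n+2s+2},\ 2-2^{1-2s/n}\Big\}\le4\log2\cdot\frac sn .
\end{equation}
The first lower bound of the right order in $n$ was found by Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}. Chen, Lu and Tang extended it to the other orders.

\medskip
\noindent\textbf{Theorem B.}
{\it {\rm(i)} \cite{DEFFL} There is $c>0$ such that $C_{n,1}\ge c/n$ for all $n\ge3$.

{\rm(ii)} \cite{CLT} There is $c>0$ such that $C_{n,s}\ge cs/n$ if $0<s<1$ and $n\ge3$, or if $0<s<1/6$ and $n\ge1$.

{\rm(iii)} \cite{CLT2} For each $s\ge1$ there is $c_s>0$ such that $C_{n,s}\ge c_s/n$ for all $n>2s$.}
\medskip

These results leave two questions open. The first is the size of $C_{n,s}$ when $s$ grows with $n$ or approaches $n/2$. The dependence of $c_s$ on $s$ is not determined in (iii), and the bound of \cite{CLT1}, which holds for all $s$, degenerates as $2s\to n$. The second is the leading coefficient as $n\to\infty$, since the constants in Theorem B are very small. The value of $C_{n,s}$ itself appears to be known only for $n=1$ and $s$ very close to $1/2$, where Peteranderl, Wei and Wu \cite{PWW} recently proved $C_{1,s}=4s/(2s+3)$.

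Our first theorem answers the first question.

\begin{theorem}\label{main}
For every $n\ge1$ and every $0<s<n/2$,
$$C_{n,s}\ge\frac{s}{8n}.$$
\end{theorem}

\begin{remark}
By \eqref{upper}, $nC_{n,s}/s$ always lies between $1/8$ and $4\log2<2.78$. The factor $1/8$ cannot be replaced by a number larger than $1$, as the case $n=1$, $s\to1/2$ of \eqref{upper} shows. We do not know whether it can be replaced by $1$.
\end{remark}

For the second question, let $\kappa$ be the largest number such that
\begin{equation}\label{kappa}
\delta(F)\ge\kappa\inf_{c,a}\|F-ce^{a\cdot x}\|_{L^2(\gamma)}^2\qquad\text{for all }N\ge1\text{ and }F\in H^1(\gamma).
\end{equation}
It was shown in \cite{DEFFL} that $\kappa>0$, by letting $n\to\infty$ in Theorem B(i). Dovetta and Serra \cite{DS} proved that $\kappa<\log2$. We show that nothing is lost in the limit $n\to\infty$.

\begin{theorem}\label{asym}
As $n\to\infty$ and $s/n\to0$, in particular as $n\to\infty$ with $s$ fixed,
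$$C_{n,s}=(4\kappa+o(1))\frac sn .$$
\end{theorem}

\begin{theorem}\label{gauss}
We have $\kappa\ge5/16$.
\end{theorem}

\begin{remark}
The limit of $nC_{n,s}/s$ therefore lies in $[5/4,\,4\log2)$. In particular $C_{n,s}\ge s/n$ when $n$ and $n/s$ are large enough. We do not determine the value of $\kappa$, nor a rate of convergence.
\end{remark}

For the HLS inequality the order of the constant is different when $s$ is close to $n/2$.

\begin{theorem}\label{thmhls}
Let $C^{HLS}_{n,s}$ be the best constant in
$$\|G\|_{\frac{2n}{n+2s}}^2-\mathcal S_{s,n}\|(-\Delta)^{-s/2}G\|_2^2\ge C^{HLS}_{n,s}\inf_{H\in\mathcal M_{HLS}}\|G-H\|_{\frac{2n}{n+2s}}^2.$$
For every $n\ge1$ and every $0<s<n/2$,
$$\frac18\cdot\frac sn\cdot\frac{n-2s}{n+2s}\le C^{HLS}_{n,s}\le\pi^2\cdot\frac sn\cdot\frac{n-2s}{n+2s}.$$
\end{theorem}

Letting $s\to0$, as in \cite{CLT}, we improve the constant in the log-Sobolev stability theorem of that paper.

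\begin{theorem}\label{thmls}
For every $n\ge1$ and every $u$ as in Theorem A,
$$LS(u)\ge\frac{\pi^{n/2}}{4n\Gamma(\frac n2)}\inf_{v\in M}\|u-v\|^2_{L^2(\Sn,d\omega)}.$$
\end{theorem}

By the local result of \cite{CLT0}, this constant is within a factor $32$ of the best one.

The proof of Theorem \ref{main} uses no rearrangement and no reduction to positive functions. It starts from the second variation argument by which Frank and Lieb \cite{FL} identified the optimizers of \eqref{hls}; see also \cite{Fr}. That argument has recently been used in \cite{PWW} and in the solution of the generalized Chang-Yang conjecture \cite{GLWY}. The obstacle to applying it to \eqref{BE}, also noted in \cite{PWW}, is that the distance to the optimizers is not smooth. We find an explicit neighbourhood of the optimizers in which it is smooth, and we compare the deficit with a concave function of the squared distance which is constant outside that neighbourhood.

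Several other ingredients are borrowed. The passage between the Sobolev and HLS inequalities follows the duality idea of Carlen \cite{Ca}. That local stability also bounds the deficit far from the optimizers is an idea of \cite{DEFFL}. Our penalization steps are in the spirit of the selection principle of Cicalese and Leonardi \cite{CL}. The proof of Theorem \ref{asym} combines cutting at a fixed height \cite{DEFFL,CLT,CLT2} with a dichotomy argument of the kind used by K\"onig \cite{Ko}, here in growing dimension.

Section 2 contains a local version of stability for the HLS inequality. We deduce Theorems \ref{main} and \ref{thmhls} from it in Section 3, and prove Theorem \ref{asym} in Section 4. The two log-Sobolev inequalities are treated in Section 5. Two computational lemmas are proved in Section 6.

\section{A local version of stability for all orders}

We work on $\Sn$ with the uniform probability measure $\sigma$. From now on, integrals and norms $\|\cdot\|_r$ on the sphere refer to $\sigma$. Put
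$$\alpha=\frac n2-s,\qquad\beta=\frac n2+s,\qquad p=\frac n\beta,\qquad q=\frac n\alpha,\qquad\theta=2-p=\frac{2s}\beta,$$
so that $p-1=\alpha/\beta$. Let $\cP$ be the integral operator whose kernel is the multiple of $|\omega-\omega'|^{-2\alpha}$ for which $\cP1=1$. Let $\pi_l$ be the projection onto spherical harmonics of degree $l$. The Funk-Hecke formula gives
$$\cP=\sum_{l\ge0}P_l\pi_l,\qquad P_l=\prod_{i=0}^{l-1}\frac{\alpha+i}{\beta+i}.$$
We give $\cH=H^{-s}(\Sn)$ the inner product $\la f,g\ra=\int f\,\cP g$ and the norm $\|\cdot\|$. Then \eqref{hls} becomes
$$D(g):=\|g\|_p^2-\|g\|^2\ge0 .$$
Its optimizers are the multiples of the unit vectors $k_\xi$, $\xi\in\R^{n+1}$, $|\xi|<1$, where
$$k_\xi=\Big(\frac{\sqrt{1-|\xi|^2}}{1-\xi\cdot\omega}\Big)^\beta,\qquad h_\xi:=\cP k_\xi=k_\xi^{p-1}.$$
A conformal map $\Theta$ with Jacobian $J_\Theta$ acts by $g\mapsto J_\Theta^{1/p}g\circ\Theta$. This action is isometric on $L^p$ and on $\cH$, and it permutes the $k_\xi$ transitively. For these facts see \cite{Li,Be1993,Fr}. Set
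$$T(g)=\sup_\xi\la g,k_\xi\ra^2,\qquad d(g)^2=\|g\|^2-T(g),\qquad\tau(g)=\frac{d(g)^2}{\|g\|^2}.$$
Thus $d(g)$ is the distance in $\cH$ to the optimizers. The supremum is attained, because $k_\xi\rightharpoonup0$ as $|\xi|\to1$.

We shall use the constants
$$c_0=\frac{2s}{\beta+13/4}<1,\qquad K^2=\frac{2n(\alpha+1)(\beta+1)}{(n+3)\alpha\beta}.$$
Since $\alpha\beta\le n^2/4$ and $n\le2\beta$, we have
\begin{equation}\label{K}
2\le K^2\le2+\frac2\alpha .
\end{equation}
The aim of this section is the following lemma.

\begin{lemma}\label{local}
For $0\le\tau\le1$ let
$$x(\tau)=K\sqrt{\frac\tau{1-\tau}},\qquad\varphi(\tau)=c_0\int_0^\tau(1-x(t))_+\,dt .$$
Then $D(g)\ge\|g\|^2\varphi(\tau(g))$ for every nonzero $g\in L^p(\Sn)$.
\end{lemma}

\subsection{Variations by coordinate functions}
For $\ve\in\R^{n+1}$ put $g^\ve=(1+\ve\cdot\omega)g$. For a function of $\ve$, we write $\nabla$ for its gradient at $\ve=0$ and $\cL$ for one half of its Laplacian at $\ve=0$. For $l\ge1$ let
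$$\mu_l=\frac{l(l+n-1)}{l(l+n-1)+\beta(\alpha-1)}=\frac{l(l+n-1)}{(l+\beta)(l+\alpha-1)},\qquad E_l=\mu_l\|\pi_lg\|^2 .$$
The $\mu_l$ are bounded, and
$$\mu_l\ge\mu_*:=\min\Big\{1,\frac n{\alpha(\beta+1)}\Big\}.$$
Note that $\mu_*=1$ if $\alpha\le1$. Since $T(g)\ge(\int g)^2$, we have
\begin{equation}\label{Elow}
\sum_{l\ge1}E_l\ge\mu_*\,d(g)^2 .
\end{equation}
The next two lemmas are proved in Section 6. Part (a) of the first is a form of the identity behind \cite{FL}.

\begin{lemma}\label{coord}
Let $g\in L^p$.

{\rm(a)} We have $\cL\|g^\ve\|^2=\sum_i\|\omega_ig\|^2=(p-1)\|g\|^2+\theta\sum_{l\ge1}E_l$.

{\rm(b)} If $\pi_1g=0$, the vector $B=(\la g,\omega_ig\ra)_i=\frac12\nabla\|g^\ve\|^2$ satisfies
$$|B|^2\le\frac{\beta+3}{\beta+2}\,\|g-\pi_0g\|^2\sum_{l\ge3}E_l .$$
\end{lemma}

\begin{lemma}\label{dist}
{\rm(a)} The function $\chi(\xi)=\int k_\xi=\int h_\xi$ is a strictly decreasing function of $|\xi|$.

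{\rm(b)} Let $g\in L^p$ satisfy $\|g\|=1$, $\int g=\sqrt{T(g)}$ and $x:=x(\tau(g))<1$. Then $\pi_1g=0$, the function $T(g^\ve)$ is smooth near $\ve=0$, and
$$\nabla T(g^\ve)=0,\qquad\cL T(g^\ve)\le(p-1)T(g)+\frac{\theta E_2}{c_0(1-x)} .$$
\end{lemma}

\subsection{Almost minimizers}
We avoid questions of existence by using the variational principle of Borwein and Preiss \cite{BP}, in the form given in \cite[Chapter 1, Theorem 4.2]{CLSW}. Let $J$ be lower semicontinuous and bounded below on a Hilbert space, let $J(g_0)<\inf J+\nu$, and let $\rho>0$. Then there are $g,g'$ with $\|g'-g_0\|<\rho$, $\|g-g'\|<\rho$ and $J(g)\le J(g_0)$, such that $g$ minimizes $J+\nu\rho^{-2}\|\cdot-g'\|^2$.

\begin{lemma}\label{almost}
Let $\Phi:\cH\to[0,\infty)$ be upper semicontinuous and homogeneous of degree two, with $\Phi\le C\|\cdot\|^2$. Assume that $\lambda=\inf\|g\|_p^2/\Phi(g)$ is finite. Then there are $g_j\in L^p$ with $\|g_j\|=1$ and $\|g_j\|_p^2/\Phi(g_j)\to\lambda$ which have the following properties.

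{\rm(a)} Write $g=g_j$ and $b=\int\omega|g|^p/\int|g|^p$. If $\Psi$ is $C^2$ near $\ve=0$, and $\Psi(\ve)\le\Phi(g^\ve)$ with equality at $0$, then as $j\to\infty$
\begin{equation}\label{second}
\frac{\nabla\Psi}{\Psi(0)}=2b+o(1),\qquad\frac{\cL\Psi}{\Psi(0)}\le p-1+\theta|b|^2+o(1).
\end{equation}
This remains true if a conformal map depending on $j$ is applied to both $g_j$ and $\Phi$.

{\rm(b)} Let $0\le\eta<1$ and $\|e\|=1$. Suppose that, along a subsequence, $\Phi$ is a constant multiple of $(1-\eta)\|\cdot\|^2+\eta\la\cdot,e\ra^2$ near $g_j$. Then along this subsequence
$$\limsup\tau(g_j)\le\frac{\alpha}{2s\mu_*}\cdot\frac\eta{1-\eta}.$$
\end{lemma}

\begin{proof}
Let $J(g)=\log\|g\|_p^2-\log\Phi(g)$, with the value $+\infty$ if $g\notin L^p$ or $\Phi(g)=0$. It is homogeneous of degree zero and bounded below. It is lower semicontinuous on $\cH\setminus\{0\}$ because $L^p$ is reflexive. Apply the principle to $J$ restricted to $\{\frac12\le\|g\|\le2\}$, with $\|g_0\|=1$, $\rho=1/8$ and $\nu\to0$. After normalizing, we get a minimizing sequence of unit vectors such that
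$$J(g_j+f)\ge J(g_j)+\la z_j,f\ra-\nu_j\|f\|^2\quad\text{for all small }f,\qquad\|z_j\|+\nu_j\to0 .$$
This property is conformally invariant. Take $f=(\ve\cdot\omega)g$, whose norm is at most $C(n,s)|\ve|$ by Lemma \ref{coord}(a). We find that $\log\|g^\ve\|_p^2-\log\Psi(\ve)$ has $\nabla=o(1)$ and $\cL\ge-o(1)$. Now \eqref{second} follows from
$$\frac{\|g^\ve\|_p^2}{\|g\|_p^2}=1+2b\cdot\ve+(p-1)\frac{\int(\ve\cdot\omega)^2|g|^p}{\int|g|^p}+\theta(b\cdot\ve)^2+O(|\ve|^3).$$

For (b), Hersch's lemma (see \cite{FL,Fr}) provides a conformal map after which $b=0$. It replaces $e$ by another unit vector. Take $\Psi=(1-\eta)\|g^\ve\|^2+\eta\la g^\ve,e\ra^2$, up to the constant factor. The second term is convex in $\ve$, and $\Psi(0)\le1$. Hence \eqref{second} and Lemma \ref{coord}(a) give
$$(1-\eta)\Big(p-1+\theta\sum_{l\ge1}E_l\Big)\le p-1+o(1).$$
We conclude by \eqref{Elow} and $(p-1)/\theta=\alpha/(2s)$.
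\end{proof}

\subsection{Dividing the second variation}
We begin the proof of Lemma \ref{local}. Fix $0<\zeta<1$ and define
$$\varphi_\zeta(\tau)=c_0\int_0^\tau(\zeta-x(t))_+\,dt,\qquad\Phi(g)=\|g\|^2\big(1+\varphi_\zeta(\tau(g))\big).$$
Since we may let $\zeta\to1$, it is enough to prove $\|g\|_p^2\ge\Phi(g)$. Suppose instead that $\lambda<1$, and take $g_j$ from Lemma \ref{almost}. As $\|g_j\|_p\ge1$, we have $\liminf\varphi_\zeta(\tau(g_j))>0$. We shall reach a contradiction by showing that $\tau(g_j)\to0$ along a subsequence.

If $x(\tau(g_j))>\zeta$ for infinitely many $j$, then $\Phi$ is a multiple of $\|\cdot\|^2$ near these $g_j$, and Lemma \ref{almost}(b) with $\eta=0$ gives the claim.

So assume $x(\tau(g_j))\le\zeta$. Write $g=g_j$, $\tau=\tau(g)$, $T=1-\tau$ and $x=x(\tau)$. After a conformal map and a change of sign, $\int g=\sqrt T$, so Lemma \ref{dist}(b) applies. The function $\psi(t)=c_0\int_0^t(\zeta-x(t'))\,dt'$ is smooth near $\tau$ and lies below $\varphi_\zeta$, with equality at $\tau$. Also
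$$\psi'(\tau)=c_0(\zeta-x)\ge0,\qquad\psi''(\tau)=-\frac{c_0x}{2\tau T}.$$
We may therefore use \eqref{second} with
$$\Psi(\ve)=G\big(\|g^\ve\|^2,T(g^\ve)\big),\qquad G(S,T)=S\big(1+\psi(1-T/S)\big).$$
At the point $(1,T)$ we have
$$G_S=1+\psi+T\psi'\ge1,\qquad G_T=-\psi',\qquad G_{SS}=T^2\psi'',\qquad G_S+TG_T=G.$$
Lemmas \ref{coord}(a) and \ref{dist}(b) now give $\nabla\Psi=2G_SB$ and
$$\cL\Psi\ge(p-1)G+\theta G_S\sum_{l\ge2}E_l-\frac{\zeta-x}{1-x}\,\theta E_2-\frac{c_0Tx}\tau|B|^2 .$$
The first relation in \eqref{second} says that $b=G_SB/G+o(1)$. Insert this in the second one and divide by $\theta G_S/G$. Using $G_S\ge1$, we obtain
\begin{equation}\label{divide}
I_1+I_2\le o(1),
\end{equation}
where, with $\vartheta=c_0/\theta=\beta/(\beta+13/4)$,
$$I_1=\Big(1-\frac{\zeta-x}{1-x}\Big)E_2,\qquad I_2=\sum_{l\ge3}E_l-\Big(\frac{\vartheta Tx}\tau+\frac{G_S}G\Big)|B|^2 .$$

\subsection{Bounds on $I_1$ and $I_2$}
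Clearly $I_1\ge(1-\zeta)E_2$. For $I_2$, note that $G_S/G\le1+\psi'\le2-x$. By Lemma \ref{coord}(b),
$$I_2\ge\Big(1-\frac{\beta+3}{\beta+2}\big[(1-\tau)\vartheta x+\tau(2-x)\big]\Big)\sum_{l\ge3}E_l .$$
For fixed $x$ the square bracket increases with $\tau$, and $\tau=x^2/(K^2+x^2)\le x^2/(2+x^2)$ by \eqref{K}. Since $x(2-x)\le1$, the bracket is at most
$$\frac{2\vartheta x+x^2(2-x)}{2+x^2}\le\frac{(2\vartheta+1)x}{2+x^2}\le\frac{2\vartheta+1}3=\frac{\beta+13/12}{\beta+13/4}<\frac{\beta+2}{\beta+3}.$$
Thus $I_2\ge c\sum_{l\ge3}E_l$ with $c>0$ independent of $j$. As $E_1=0$, \eqref{divide} and \eqref{Elow} give $\tau(g_j)\to0$. This proves Lemma \ref{local}.\qed

\section{Stability of Sobolev and HLS inequalities with uniform lower bounds}

Let $C^*=C^*_{n,s}$ be the best constant in $D(g)\ge C^*d(g)^2$, $g\in L^p$. Step 1 relates it to $C_{n,s}$. In Steps 2 and 3 we prove
\begin{equation}\label{goal}
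\frac sn\Big(1+\frac1{C^*}\Big)\le8,
\end{equation}
which then gives Theorem \ref{main}. Step 4 is the proof of Theorem \ref{thmhls}.

\medskip
\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{dual}
\frac{C^*}{1+C^*}\le C_{n,s}\le C^* .
\end{equation}
Write a function in $H^s(\Sn)$ as $\cP f$ with $f\in\cH$. Then $C_{n,s}$ is the best constant in $\|f\|^2-\|\cP f\|_q^2\ge C_{n,s}d(f)^2$.

Given $f$, choose $g$ with $\|g\|_p=1$ and $\|\cP f\|_q=\la f,g\ra$. Write $g=mk_\xi+r$ with $r\perp k_\xi$ and $\|r\|=d(g)$. Then $m^2+(1+C^*)\|r\|^2\le1$, and the Cauchy-Schwarz inequality gives
$$\la f,g\ra^2\le\la f,k_\xi\ra^2+\frac{\|f\|^2-\la f,k_\xi\ra^2}{1+C^*}\le\|f\|^2-\frac{C^*}{1+C^*}\,d(f)^2 .$$
Conversely, $\|\cP g\|_q\ge\|g\|^2/\|g\|_p$ for nonzero $g\in L^p$, so $\|g\|^2-\|\cP g\|_q^2\le D(g)$. This proves \eqref{dual}.

\medskip
\noindent\textbf{Step 2: the case $\alpha>2$.} The function $\varphi$ is concave, and it is constant for $\tau\ge\tau_*:=1/(K^2+1)$. Integration by parts gives $\varphi(\tau_*)=c_0\int_0^1\frac{x^2}{K^2+x^2}\,dx$. Hence, using the Cauchy-Schwarz inequality for the first bound,
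\begin{equation}\label{phistar}
\varphi(\tau_*)\ge\frac{c_0}{3K^2+9/5},\qquad\varphi(\tau_*)\ge\frac{c_0\tau_*}3 .
\end{equation}
By Lemma \ref{local} and concavity, $C^*\ge\varphi(1)=\varphi(\tau_*)$. If $\alpha>2$, then $n\ge5$, $K^2\le3$ and $\beta+13/4\le5n/4$. Therefore
$$\frac sn\Big(1+\frac1{C^*}\Big)\le\frac12+\frac{54}5\cdot\frac{\beta+13/4}{2n}\le\frac{29}4 .$$

\medskip
\noindent\textbf{Step 3: the case $\alpha\le2$.} Here $\tau_*$ may be small. We use a penalization to replace a given function by one with $\tau\le\tau_*+o(1)$. Define $\eta\in(0,1)$ by
$$\frac1\eta=1+\frac\alpha{2s\mu_*\tau_*}.$$
Let $e\in L^p$ with $\|e\|=1$, and apply Lemma \ref{almost} to $\Phi(g)=(1-\eta)\|g\|^2+\eta\la g,e\ra^2$. Part (b) gives $\limsup\tau(g_j)\le\tau_*$. By Lemma \ref{local}, concavity and \eqref{phistar},
$$\|g_j\|_p^2\ge1+\frac{c_0}3\,d(g_j)^2-o(1).$$
Put $y_j=\|e-\la e,g_j\ra g_j\|$. Then $\Phi(g_j)=1-\eta y_j^2$ and $d(e)\le d(g_j)+y_j$. Since $\Phi(e)=1$,
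$$\|e\|_p^2\ge\lambda=\frac{\|g_j\|_p^2}{1-\eta y_j^2}+o(1)\ge1+\frac{c_0}3\,d(g_j)^2+\eta y_j^2-o(1)\ge1+\frac{d(e)^2}{3/c_0+1/\eta}-o(1).$$
Thus $1/C^*\le3/c_0+1/\eta$, that is,
\begin{equation}\label{three}
\frac sn\Big(1+\frac1{C^*}\Big)\le\frac{2s}n+\frac{3(\beta+13/4)}{2n}+\frac{\alpha(K^2+1)}{2n\mu_*}.
\end{equation}

Let $n\ge2$. The first two terms are at most $1$ and $4$. By \eqref{K}, $\alpha(K^2+1)\le3\alpha+2$. If $\alpha\le1$, the third term is therefore at most $5/4$. If $1<\alpha\le2$, then $n\ge3$ and $1/\mu_*\le\alpha\le2$, so it is at most $8/3$. In both cases the sum is less than $8$.

If $n=1$, then $\mu_*=1$, $\alpha=1-\beta$ and $2s=2\beta-1$. The right side of \eqref{three} equals
$$\frac{11\beta}4+\frac{37}8+\frac1{2\beta}\le\frac{63}8\qquad\text{for }\frac12<\beta<1.$$
This proves \eqref{goal} and Theorem \ref{main}.

\medskip
\noindent\textbf{Step 4: the HLS inequality.} On the sphere, $C^{HLS}_{n,s}$ is the best constant in $D(g)\ge C^{HLS}_{n,s}\inf_{c,\xi}\|g-ck_\xi\|_p^2$.

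Ball, Carlen and Lieb \cite{BCL} proved that for $1<p\le2$,
$$\tfrac12\big(\|f+g\|_p^2+\|f-g\|_p^2\big)\ge\|f\|_p^2+(p-1)\|g\|_p^2 .$$
It follows that $\|\cdot\|_p^2$ exceeds its tangent plane at $k$ by at least $(p-1)\|\cdot-k\|_p^2$. At $k=ck_\xi$ its differential is $2\la k,\cdot\ra$, and $\|k\|_p=\|k\|$. Taking $k$ nearest to $g$ in $\cH$, we get
$$(p-1)\|g-k\|_p^2\le\|g\|_p^2-2\la g,k\ra+\|k\|^2=D(g)+d(g)^2\le\Big(1+\frac1{C^*}\Big)D(g).$$
The lower bound in Theorem \ref{thmhls} follows from \eqref{goal}.

For the upper bound take $g=1+tf$ with $f=\omega_1\omega_2$ and $t\downarrow0$. Then
$$D(g)=t^2(p-1-P_2)\|f\|_2^2+O(t^3),\qquad p-1-P_2=\frac\alpha\beta\cdot\frac{2s}{\beta+1}\le\frac\alpha\beta\cdot\frac{4s}n .$$
If $\|g-ck_\xi\|_p=O(t)$, then $\|1-ck_\xi\|=O(t)$, so $c-1$ and $\xi$ are $O(t)$. Hence $ck_\xi$ is an affine function up to $O(t^2)$. Affine functions have zero integral against $\operatorname{sgn}f$, so $\|g-ck_\xi\|_p\ge t\|f\|_1-O(t^2)$. Finally
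$$\|f\|_1=\frac2{\pi(n+1)},\qquad\|f\|_2^2=\frac1{(n+1)(n+3)}\le\frac{\pi^2}4\|f\|_1^2 .$$
This completes the proof of Theorem \ref{thmhls}.\qed

\section{The exact asymptotic constant}

Throughout this section $(n,s)$ runs along a sequence with $n\to\infty$ and $s/n\to0$. Functions on $\Sn$ depend on the index of the sequence, which we suppress. Since $\theta\sim4s/n$, by \eqref{dual} it is enough to show that $C^*/\theta\to\kappa$.

In $L^2(\gamma)$, with inner product $\la\cdot,\cdot\ra_\gamma$, consider the unit vectors $e_a=e^{a\cdot x-|a|^2}$. Put $T_\gamma(F)=\sup_a\la F,e_a\ra_\gamma^2$. The infimum in \eqref{kappa} equals $\|F\|_\gamma^2-T_\gamma(F)$.

We collect some elementary limits. Let $L_l=l(l+n-1)$. For fixed $l$,
\begin{equation}\label{eig}
(1-P_l)/\theta\to l,\qquad L_l/n\to l .
\end{equation}
Next, let $\xi=2a/\sqrt n$ with $a\in\R^{n+1}$, and let $R$ be fixed. Then
\begin{equation}\label{bub}
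\sup_{|a|\le R}\big\|h_\xi(x/|x|)-e_a(x)\big\|_{L^4(\gamma)}\to0,\qquad\sup_{|a|\ge R}\int h_\xi\le e^{-R^2/2}+o(1).
\end{equation}
Indeed, we may take $a$ along the first axis. Then $\log h_\xi=\sqrt n\,a\cdot\omega-|a|^2+o(1)$ when $\sqrt n\,\omega_1$ is bounded. Moreover $\sqrt n\,x_1/|x|\to x_1$ in probability, with bounded exponential moments. This gives the first limit. The second follows from the first and Lemma \ref{dist}(a). Note also that $\|h_\xi\|_2\le\|h_\xi\|_q=1$.

Finally, uniformly for bounded $I\ge0$,
\begin{equation}\label{power}
I^{2/p}=I+\tfrac\theta2I\log I+O(\theta^2).
\end{equation}
Expanding $|g|^p$ as well, we find for sequences bounded in $L^4$ that
\begin{equation}\label{expand}
D(g)=\sum_l(1-P_l)\|\pi_lg\|_2^2-\frac\theta2\Ent(g^2)+o(\theta).
\end{equation}

\subsection{The upper bound}
This half of Theorem \ref{asym} is the limiting argument of \cite{DEFFL}.

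\begin{lemma}\label{up}
We have $\limsup C^*/\theta\le\kappa$. Moreover, if $\|F\|_\gamma=1$ and $\tau=1-T_\gamma(F)$, then
\begin{equation}\label{gloc}
\delta(F)\ge\varphi_\infty(\tau):=\int_0^\tau\Big(1-\sqrt{\frac{2t}{1-t}}\Big)_+dt .
\end{equation}
\end{lemma}

\begin{proof}
Polynomials are dense in $H^1(\gamma)$. By Fatou's lemma, $\delta(F)\ge\limsup\delta(F_j)$ if $F_j\to F$ in $H^1(\gamma)$. So it suffices to consider a polynomial $F$ on $\R^N$.

Let $g(\omega)=F(\sqrt n\,\omega_1,\dots,\sqrt n\,\omega_N)$. Then $g(x/|x|)-F(x_1,\dots,x_N)\to0$ in every $L^r(\gamma)$ with $r<\infty$, and $\frac1n\int|\nabla_{\Sn}g|^2\to\int|\nabla F|^2d\gamma$. Since $g$ has bounded degree, \eqref{eig} and \eqref{expand} give $\|g\|\to\|F\|_\gamma$ and $D(g)/\theta\to\delta(F)$.

We also have $\limsup T(g)\le T_\gamma(F)$. For $|a|\le R$ this follows from the first part of \eqref{bub}. For $|a|\ge R$ use the second part and $|\int gh_\xi|\le\|g\|_4\|h_\xi\|_1^{1/2}$. The first assertion follows. The second follows from Lemma \ref{local}, since $c_0/\theta\to1$ and $K^2\to2$.
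\end{proof}

\subsection{The lower bound for bounded functions}

\begin{lemma}\label{bounded}
If $|f|\le M$ with $M$ fixed, then $D(f)/\theta\ge\kappa\,d(f)^2-o(1)$.
\end{lemma}

\begin{proof}
Put $\mathcal E=\theta^{-1}\sum_l(1-P_l)\|\pi_lf\|_2^2$. By \eqref{expand} we may assume that $\mathcal E$ is bounded. Fix $t>0$. Since $1-P_l$ increases with $l$, \eqref{eig} gives
$$\min\{L_l/n,1/t\}\le(1+o(1))(1-P_l)/\theta\qquad\text{uniformly in }l.$$
Let $\tilde f=e^{t\Delta/n}f$ and $F(x)=\tilde f(x/|x|)$ on $\R^{n+1}$. Then $|F|\le M$, and
$$\|f-\tilde f\|_2^2\le(1+o(1))\,t\,\mathcal E,\qquad\int|\nabla F|^2d\gamma=\frac1{n-1}\int|\nabla_{\Sn}\tilde f|^2\le(1+o(1))\,\mathcal E .$$
For $|a|\ge R$ we have $|\la F,e_a\ra_\gamma|\le Me^{-R^2/2}$. Together with \eqref{bub}, this shows that $T_\gamma(F)\le T(\tilde f)+o(1)$. Hence \eqref{kappa} gives
$$\mathcal E-\tfrac12\Ent(\tilde f^2)\ge\kappa\big(\|\tilde f\|_2^2-T(\tilde f)\big)-o(1)\ge\kappa\,d(\tilde f)^2-o(1).$$
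On functions bounded by $M$, both $\Ent(f^2)$ and $d(f)^2$ are uniformly continuous in $L^2$, with a modulus independent of $n$. We conclude by letting $t\to0$ and using \eqref{expand}.
\end{proof}

\subsection{The lower bound for general functions}

\begin{lemma}\label{general}
Let $0<t\le1$. If $\|g\|=1$ and $\limsup T(g)\le t$, then
$$\liminf D(g)/\theta\ge\kappa(1-t).$$
\end{lemma}

\begin{proof}
We prove the statement for all $t\ge1/k$ by induction on $k$. The case $k=1$ is trivial. Assume it for $k$, and let $\frac1{k+1}\le t<\frac1k$.

\emph{Step 1: reduction to $T(g)=t$.} Increasing $t$ slightly, we may assume $T(g)\le t$. For each fixed $(n,s)$, apply Lemma \ref{almost} to the function $\Phi$ which equals $\|\cdot\|^2$ on the closed set $\{T\le t\|\cdot\|^2\}$ and vanishes elsewhere. By part (b) with $\eta=0$, only finitely many of the resulting almost minimizers have $T<t$. So, among unit vectors, $D$ has the same infimum on $\{T\le t\}$ as on $\{T=t\}$.

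We may thus assume that $T(g)=t$, that $\int g=\sqrt t$, and that $D(g)/\theta$ has a finite limit. In particular $\int|g|^p\to1$. Along a subsequence, $|g|$ converges in law to a random variable $Y$. Since $p\to2$, the functions $|g|^{3/2}$ are uniformly integrable. By this and Fatou's lemma,
$$t\le(\E Y)^2\le m:=\E Y^2\le1 .$$

\emph{Step 2: cutting at height $M$.} For $M\ge3$ put
$$f=\max\{-M,\min\{g,M\}\},\qquad w=g-f,\qquad\rho(M)=4M\,\E[Y\log Y;\,Y\ge M].$$
By Fubini's theorem, $\int_3^\infty\frac{\rho(M)}{M\log M}\,dM\le C\,\E Y^2<\infty$. So there is a sequence $M\to\infty$ along which $\rho(M)\to0$. We take $M$ from this sequence, and write $o_M(1)$ for quantities that tend to zero along it.

For $y>0$ and $z=M+y$ we have the identity
$$2My-(z^p-M^p-y^p)=2My(1-z^{-\theta})+M^2(M^{-\theta}-z^{-\theta})+y^2(y^{-\theta}-z^{-\theta}).$$
The three terms on the right are nonnegative. They are at most $2\theta Mz\log z$, $\theta Mz$ and $\theta Mz$ respectively. Therefore
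\begin{equation}\label{cut}
0\le\int|f|^p+\int|w|^p+2M\int|w|-\int|g|^p\le\theta\big(\rho(M)+o(1)\big).
\end{equation}
Since $\cP$ has a positive kernel and $\cP1=1$, we also have $\la f,w\ra\le M\int|w|$.

Let $m_1=\lim\int|f|^p=\E\min\{Y,M\}^2$ and $m_2=\lim\int|w|^p$. By \eqref{cut},
$$m_1+m_2+2M\,\E(Y-M)_+=1 .$$
Hence $m_1=m+o_M(1)$ and $m_2=1-m+o_M(1)$. Combining \eqref{cut}, \eqref{power} and $\|g\|^2\le\|f\|^2+\|w\|^2+2M\int|w|$, we obtain
\begin{equation}\label{split}
\frac{D(g)}\theta\ge\frac{D(f)}\theta+\frac{D(w)}\theta-\frac12(m_1\log m_1+m_2\log m_2)-\rho(M)-o(1).
\end{equation}
In particular $D(f)$ and $D(w)$ tend to zero. So $\|f\|^2\to m_1$ and $\|w\|^2\to m_2$.

\emph{Step 3: no optimizer is close to both parts.} We claim that
\begin{equation}\label{over}
\limsup\max\{T(f),T(w)\}\le t+o_M(1).
\end{equation}
Given $\epsilon>0$, choose $M_0$ with $\E(Y-M_0)_+^2<\epsilon^2$, and then $R$ with $M_0e^{-R^2/2}<\epsilon$. If $|\xi|\ge2R/\sqrt n$, then \eqref{bub} gives
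$$|\la f,k_\xi\ra|\le M_0\int h_\xi+\|(|f|-M_0)_+\|_2\le2\epsilon+o(1).$$
If $|\xi|\le2R/\sqrt n$, then $\|h_\xi\|_3\le C_R$ by \eqref{bub}. So, for large $M$,
$$|\la w,k_\xi\ra|\le C_R\|w\|_{3/2}\le C_R\big(\E(Y-M)_+^{3/2}\big)^{2/3}+o(1)\le2\epsilon+o(1).$$
For every $\xi$, one of the two products is thus small, and their sum has modulus at most $\sqrt t$. This proves \eqref{over}.

\emph{Step 4: conclusion.} By Lemma \ref{bounded} and \eqref{over},
$$\liminf D(f)/\theta\ge\kappa(m-t)-o_M(1).$$
If $1-m>t$, then $\frac t{1-m}\ge\frac t{1-t}\ge\frac1k$, so the induction hypothesis applies to $w/\|w\|$. In all cases we get
$$\liminf D(w)/\theta\ge\kappa(1-m-t)_+-o_M(1).$$
Since $t\le m$, we have $(1-m-t)_+\ge1-m-\min\{m,1-m\}$. Letting $M\to\infty$ in \eqref{split}, we arrive at
$$\lim\frac{D(g)}\theta\ge\kappa(1-t)-\kappa\min\{m,1-m\}-\frac12\big(m\log m+(1-m)\log(1-m)\big).$$
By concavity, the last term, with its sign, is at least $\log2\cdot\min\{m,1-m\}$. Since $\kappa\le\log2$ by \cite{DS}, the induction is complete.
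\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Choose unit vectors $g$ with $\tau(g)>0$ and $D(g)/\tau(g)\le C^*+o(\theta)$. Along a subsequence, $\tau(g)\to\tau$. If $\tau>0$, Lemma \ref{general}, applied with $t\downarrow1-\tau$, gives $\liminf C^*/\theta\ge\kappa$. If $\tau=0$, Lemma \ref{local} gives $\liminf C^*/\theta\ge\lim c_0/\theta=1>\kappa$. Together with Lemma \ref{up}, this shows that $C^*/\theta\to\kappa$.
\end{proof}

\section{Global stability of log-Sobolev inequalities}

\subsection{The Gaussian inequality}
In this subsection all norms and inner products are those of $L^2(\gamma)$. Inequality \eqref{gloc} is effective near the optimizers. The next lemma is effective far from them.

\begin{lemma}\label{far}
If $u\in H^1(\gamma)$, $\|u\|=1$ and $v\in L^2(\gamma)$, then
$$\delta(u)+\|u-v\|^2+T_\gamma(v)\ge\frac12 .$$
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and let $\delta_\epsilon(u)=\delta(u)+\epsilon\|\nabla u\|^2$. It is enough to prove the bound for
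$$J(u,v)=\delta_\epsilon(u)+\|u-v\|^2+T_\gamma(v).$$

\emph{Existence of a minimizer.} A minimizing sequence $(u_j,v_j)$ is bounded in $H^1(\gamma)\times L^2(\gamma)$. By the compact embedding of $H^1(\gamma)$ in $L^2(\gamma)$, we may assume that it converges weakly to $(u,v)$, with $u_j\to u$ in $L^2$ and almost everywhere. The log-Sobolev inequality bounds $u_j$ in $L^2\log L$. So the Brezis-Lieb lemma \cite{BrLi83} for $t^2\log t^2$ applies and gives
$$\delta(u_j)=\delta(u)+\delta(u_j-u)+o(1)\ge\delta(u)+o(1).$$
The other terms of $J$ are convex and continuous. Hence $(u,v)$ is a minimizer.

The unitary maps $f\mapsto e_af(\cdot-2a)$ preserve $\delta$ and $T_\gamma$, and turn $\|\nabla f\|^2$ into $\|\nabla f+af\|^2$. Minimality therefore gives
\begin{equation}\label{center}
\int u\nabla u\,d\gamma=0 .
\end{equation}

\emph{Variation of $v$.} Minimality in $v$ says that $z=u-v$ is a subgradient of $\frac12T_\gamma$ at $v$. In particular $v\ne0$. So $T_\gamma(v)>0$, and the set $A$ of points $a$ where $\la v,e_a\ra^2$ is maximal is compact. By Danskin's formula for the subdifferential of a maximum \cite{Da},
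$$z=\int_A\la v,e_a\ra\,e_a\,d\nu(a)$$
for a probability measure $\nu$. In particular $z$ and $v$ lie in $H^1(\gamma)$. The operator $L=-\Delta+x\cdot\nabla$ satisfies $Le_a=a\cdot\nabla_ae_a+|a|^2e_a$, and $\nabla_a\la v,e_a\ra=0$ on $A$. Thus $\la\nabla v,\nabla z\ra=T_\gamma(v)\int|a|^2d\nu\ge0$, and
\begin{equation}\label{vv}
\la\nabla u,\nabla v\ra=\|\nabla u\|^2-\la\nabla v,\nabla z\ra-\|\nabla z\|^2\le\|\nabla u\|^2 .
\end{equation}

\emph{Variation of $u$.} For every $f\in H^1(\gamma)$, minimality gives
$$\delta_\epsilon(f)-2\|f\|\la f,v\ra\ge\|f\|^2\big(\delta_\epsilon(u)-2\la u,v\ra\big).$$
Apply this to $u_y(x)=u(\sqrt{1-t}\,x+\sqrt t\,y)$, and take the expectation over $y$ with law $\gamma$. With $R(y)=\|u_y\|$ we have $\E R^2=1$, and we find
\begin{equation}\label{uu}
t(1+\epsilon)\|\nabla u\|^2\le\tfrac12\Ent(R^2)+2\la u,v\ra-2\,\E\big[R\la u_y,v\ra\big].
\end{equation}

Now $|\nabla R|\le\sqrt t\,|\int u_y(\nabla u)_y\,d\gamma|/R$. As $t\to0$, the pair $(u_y,(\nabla u)_y)$ tends to $(u,\nabla u)$ in $L^2(\gamma\otimes\gamma)$. So $|\nabla R|/\sqrt t$ tends to zero in probability, by \eqref{center}. It is dominated by $\|(\nabla u)_y\|$, which converges in $L^2$. Hence $\E|\nabla R|^2=o(t)$. The log-Sobolev and Poincar\'e inequalities then give
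$$\Ent(R^2)=o(t),\qquad\E(R-1)^2=2(1-\E R)=o(t).$$
By Mehler's formula, $\E u_y=(1-t)^{L/2}u$. So $\E\|u_y-u\|^2=O(t)$, and
$$\E\big[R\la u_y,v\ra\big]=\E\la u_y,v\ra+o(t)=\la u,v\ra-\tfrac t2\la\nabla u,\nabla v\ra+o(t).$$
Thus \eqref{uu} yields $(1+\epsilon)\|\nabla u\|^2\le\la\nabla u,\nabla v\ra$. By \eqref{vv}, $u=\pm1$. With $m=\la u,v\ra$, we conclude that $J(u,v)\ge(1-m)^2+m^2\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Let $\|F\|=1$ and $\tau=1-T_\gamma(F)$. Lemma \ref{far} with $u=F$ and $v=F/(2-\tau)$ gives
$$\delta(F)\ge\frac\tau{2(2-\tau)}.$$
This is at least $5\tau/16$ when $\tau\ge2/5$. As in \eqref{phistar}, with $K^2=2$, we have $\varphi_\infty(2/5)=\varphi_\infty(1/3)\ge5/39>1/8$. So for $\tau\le2/5$, \eqref{gloc} and concavity also give $\delta(F)\ge5\tau/16$.
\end{proof}

\subsection{The inequality on the sphere}

\begin{proof}[Proof of Theorem \ref{thmls}]
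By density and Fatou's lemma, we may assume that $u$ is a finite sum of spherical harmonics. Put $H_l=\sum_{i=0}^{l-1}(i+n/2)^{-1}$. The Funk-Hecke formula (see \cite{Be1997} and \cite[Section 4]{CLT}) gives
$$LS(u)=\frac{4\pi^{n/2}|\Sn|}{\Gamma(\frac n2)}\Big(\sum_lH_l\|\pi_lu\|_2^2-\frac1n\Ent(u^2)\Big).$$
Let $s\to0$ with $n$ fixed. Then $1-P_l=2sH_l+O(s^2)$ and $\theta=4s/n+O(s^2)$. The expansion \eqref{expand} still holds, so by \eqref{goal}
$$LS(u)=\frac{2\pi^{n/2}|\Sn|}{\Gamma(\frac n2)}\lim_{s\to0}\frac{D(u)}s\ge\frac{\pi^{n/2}|\Sn|}{4n\Gamma(\frac n2)}\liminf_{s\to0}d(u)^2 .$$
The functions $h_\xi$ converge to the normalized positive elements of $M$, uniformly for $|\xi|\le r<1$. For $|\xi|\ge r$, Lemma \ref{dist}(a) bounds $|\int uh_\xi|$ by $\|u\|_\infty$ times the value of $\chi$ at radius $r$. The limit of this bound as $s\to0$ tends to zero as $r\to1$. Hence $\liminf d(u)^2\ge\inf_{v\in M}\|u-v\|_2^2$, which proves the theorem.
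\end{proof}

\section{Proofs of Lemmas \ref{coord} and \ref{dist}}

\begin{proof}[Proof of Lemma \ref{coord}]
(a) The operator $\sum_i\omega_i\cP\omega_i$ commutes with orthogonal transformations. So it suffices to consider a harmonic homogeneous polynomial $Y$ of degree $l$. For $l=0$ the claim is $P_1=p-1$.

For $l\ge1$, the function $\omega_iY$ has components of degrees $l\pm1$, and the lower one is $\partial_iY/(2l+n-1)$. Since $\sum_i\|\partial_iY\|_2^2=l(2l+n-1)\|Y\|_2^2$, we get
\begin{align*}
\frac{\sum_i\|\omega_iY\|^2}{\|Y\|^2}&=\frac l{2l+n-1}\cdot\frac{\beta+l-1}{\alpha+l-1}+\frac{l+n-1}{2l+n-1}\cdot\frac{\alpha+l}{\beta+l}\\
&=1-\frac{2s(\alpha-1)}{(l+\beta)(l+\alpha-1)}=p-1+\theta\mu_l .
\end{align*}

(b) Let $e\in\R^{n+1}$ be a unit vector. Decompose the harmonics of degree $l$ according to their degree $k$ on the equator $e^\perp$. By the three-term recurrence for Gegenbauer polynomials, $\pi_{l+1}(e\cdot\omega)\pi_l$ preserves $k$ and has squared singular values
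$$\frac{(l+1-k)(l+k+n-1)}{(2l+n-1)(2l+n+1)}\le\frac{(l+1)(l+n-1)}{(2l+n)^2-1}=:a_l^2 .$$
Since $\pi_1g=0$,
$$B\cdot e=\sum_{l\ge2}(P_l+P_{l+1})\int(e\cdot\omega)\,\pi_lg\;\pi_{l+1}g\le\sum_{l\ge2}\frac{(2l+n)\,a_l}{\sqrt{(l+\alpha)(l+\beta)}}\,\|\pi_lg\|\,\|\pi_{l+1}g\| .$$
The square of the last coefficient equals
$$\frac{(2l+n)^2}{(2l+n)^2-1}\cdot\frac{l+n-1}{l+n}\cdot\frac{l+\beta+1}{l+\beta}\;\mu_{l+1}\le\frac{\beta+3}{\beta+2}\,\mu_{l+1},$$
because the product of the first two factors is at most $1$. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dist}]
Fix a unit vector $e$ and put $\omega_e=e\cdot\omega$. For $\xi=(\tanh t)e$ we have
$$k_\xi=k(t):=(\cosh t-\omega_e\sinh t)^{-\beta}.$$
This is the orbit of $1$ under a one-parameter conformal group. Its generator $X$ is skew-symmetric in $\cH$, and
$$X1=\beta\omega_e,\qquad X^21=\beta(\beta+1)\omega_e^2-\beta .$$
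Write $\chi(t)=\la k(t),1\ra$. For $t>0$ the function $k(t)$ is increasing in $\omega_e$, so
$$\chi'(t)=-\la k(t),X1\ra=-\alpha\int k(t)\,\omega_e<0 .$$
This proves (a).

We next estimate $\Pi k(t)$, where $\Pi=1-\pi_0-\pi_1$. By symmetry, $\pi_1k(t)=|\chi'(t)|\,X1/\|X1\|^2$. By skew-symmetry and $\Pi X1=0$,
$$\frac12\frac d{dt}\|\Pi k\|^2=\la\Pi k,X\pi_1k\ra\le|\chi'|\,\frac{\|\Pi X^21\|}{\|X1\|^2}\,\|\Pi k\| .$$
Here
$$\|X1\|^2=\frac{\alpha\beta}{n+1},\qquad\|\Pi X^21\|^2=\frac{2n\,\alpha(\alpha+1)\beta(\beta+1)}{(n+1)^2(n+3)},$$
so the quotient equals $K$. Integrating in $t$, we obtain
\begin{equation}\label{reach}
\|\Pi k_\xi\|\le K\big(1-\chi(\xi)\big)\qquad\text{for all }\xi .
\end{equation}

Now let $g$ be as in (b), and put $m=\int g$, so that $T=T(g)=m^2$. The function $\la g,k_\xi\ra$ is maximal at $\xi=0$, which gives $\pi_1g=0$. Since $K\|\Pi g\|=mx$, \eqref{reach} yields
\begin{equation}\label{unique}
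|\la g,k_\xi\ra|\le m\big[1-(1-x)(1-\chi(\xi))\big].
\end{equation}
Define symmetric matrices $Z$ and $W$ of trace zero by
$$\int g\,\omega\otimes\omega=\frac m{n+1}(I+Z),\qquad W=\frac{\alpha+1}\beta Z .$$
We have $h_\xi=1+\alpha\,\xi\cdot\omega+\frac{\alpha(\alpha+1)}2(\xi\cdot\omega)^2-\frac\alpha2|\xi|^2+O(|\xi|^3)$. Therefore
\begin{equation}\label{taylor}
\la g^\ve,k_\xi\ra=m+\frac{\alpha m}{n+1}\Big[\xi\cdot(I+Z)\ve-\frac\beta2\,\xi\cdot(I-W)\xi\Big]+O(|\xi|^3+|\ve|^3).
\end{equation}
The same expansion gives $1-\chi(\xi)=\frac{\alpha\beta}{2(n+1)}|\xi|^2+O(|\xi|^3)$. Comparing \eqref{taylor} at $\ve=0$ with \eqref{unique}, we see that $I-W\ge(1-x)I$.

So the maximum at $\xi=0$ is nondegenerate, and by \eqref{unique} it is strict and global. Since $|\la g^\ve-g,k_\xi\ra|\le C|\ve|$ uniformly in $\xi$, the maximizers for $g^\ve$ are close to $0$. By the implicit function theorem $T(g^\ve)$ is smooth near $\ve=0$, and \eqref{taylor} gives
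$$T(g^\ve)=T+\frac{\alpha T}{\beta(n+1)}\,\ve\cdot(I+Z)^2(I-W)^{-1}\ve+O(|\ve|^3).$$
In particular $\nabla T(g^\ve)=0$. Write $I+Z=(I-W)+\frac{n+1}\beta Z$ and take the trace. This gives
\begin{equation}\label{LT}
\cL T(g^\ve)\le(p-1)T+\frac{\alpha(n+1)}{\beta^3(1-x)}\,T\tr Z^2 .
\end{equation}

On the other hand, $\pi_2g=\frac{(n+3)m}2\,\omega\cdot Z\omega$ and $\|\pi_2g\|_2^2=\frac{n+3}{2(n+1)}T\tr Z^2$. Hence
$$\theta E_2=\frac{2s\alpha(n+3)}{\beta^2(\beta+1)(\beta+2)}\,T\tr Z^2 .$$
In view of \eqref{LT}, it remains to check that
$$c_0\le\frac{2s\beta(n+3)}{(\beta+1)(\beta+2)(n+1)}.$$
Since $n\le2\beta$, we have $\frac{n+3}{n+1}\ge\frac{2\beta+3}{2\beta+1}$. The required inequality then follows from
$$\beta\big(\beta+\tfrac{13}4\big)(2\beta+3)-(\beta+1)(\beta+2)(2\beta+1)=\tfrac14(2\beta-1)(5\beta+8)\ge0 .\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} T. Aubin, \textit{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}. J. Differential Geom. \textbf{11} (1976), 573--598.

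\bibitem{BCL} K. Ball, E. Carlen and E. Lieb, \textit{Sharp uniform convexity and smoothness inequalities for trace norms}. Invent. Math. \textbf{115} (1994), 463--482.

\bibitem{BaWeWi} T. Bartsch, T. Weth and M. Willem, \textit{A Sobolev inequality with remainder term and critical equations on domains with topology for the polyharmonic operator}. Calc. Var. Partial Differential Equations \textbf{18} (2003), 253--268.

\bibitem{Be1993} W. Beckner, \textit{Sharp Sobolev inequalities on the sphere and the Moser-Trudinger inequality}. Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{Be1997} W. Beckner, \textit{Logarithmic Sobolev inequalities and the existence of singular integrals}. Forum Math. \textbf{9} (1997), 303--323.

\bibitem{BiEg} G. Bianchi and H. Egnell, \textit{A note on the Sobolev inequality}. J. Funct. Anal. \textbf{100} (1991), 18--24.

\bibitem{BP} J. Borwein and D. Preiss, \textit{A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions}. Trans. Amer. Math. Soc. \textbf{303} (1987), 517--527.

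\bibitem{BrLi83} H. Brezis and E. Lieb, \textit{A relation between pointwise convergence of functions and convergence of functionals}. Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

\bibitem{BrLi} H. Brezis and E. Lieb, \textit{Sobolev inequalities with remainder terms}. J. Funct. Anal. \textbf{62} (1985), 73--86.

\bibitem{Ca} E. Carlen, \textit{Duality and stability for functional inequalities}. Ann. Fac. Sci. Toulouse Math. \textbf{26} (2017), 319--350.

\bibitem{CLT0} L. Chen, G. Lu and H. Tang, \textit{Sharp stability of log-Sobolev and Moser-Onofri inequalities on the sphere}. J. Funct. Anal. \textbf{285} (2023), 110022.

\bibitem{CLT1} L. Chen, G. Lu and H. Tang, \textit{Stability of Hardy-Littlewood-Sobolev inequalities with explicit lower bounds}. Adv. Math. \textbf{450} (2024), 109778.

\bibitem{CLT} L. Chen, G. Lu and H. Tang, \textit{Optimal asymptotic lower bound for stability of fractional Sobolev inequality and the stability of Log-Sobolev inequality on the sphere}. arXiv:2312.11787.

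\bibitem{CLT2} L. Chen, G. Lu and H. Tang, \textit{Optimal stability of Hardy-Littlewood-Sobolev and Sobolev inequalities of arbitrary orders with dimension-dependent constants}. arXiv:2405.17727.

\bibitem{ChFrWe} S. Chen, R. Frank and T. Weth, \textit{Remainder terms in the fractional Sobolev inequality}. Indiana Univ. Math. J. \textbf{62} (2013), 1381--1397.

\bibitem{CL} M. Cicalese and G. Leonardi, \textit{A selection principle for the sharp quantitative isoperimetric inequality}. Arch. Ration. Mech. Anal. \textbf{206} (2012), 617--643.

\bibitem{CLSW} F. Clarke, Yu. Ledyaev, R. Stern and P. Wolenski, \textit{Nonsmooth analysis and control theory}. Graduate Texts in Mathematics 178, Springer, 1998.

\bibitem{Da} J. Danskin, \textit{The theory of max-min, with applications}. SIAM J. Appl. Math. \textbf{14} (1966), 641--664.

\bibitem{DEFFL} J. Dolbeault, M. Esteban, A. Figalli, R. Frank and M. Loss, \textit{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}. Camb. J. Math. \textbf{13} (2025); arXiv:2209.08651.

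\bibitem{DS} S. Dovetta and E. Serra, \textit{Existence of optimizers for the sharp stability constant in the logarithmic Sobolev inequality}. arXiv:2606.23225.

\bibitem{Fr} R. Frank, \textit{The sharp Sobolev inequality and its stability: An introduction}. arXiv:2304.03115.

\bibitem{FL} R. Frank and E. Lieb, \textit{A new, rearrangement-free proof of the sharp Hardy-Littlewood-Sobolev inequality}. Oper. Theory Adv. Appl. \textbf{219}, Birkh\"auser, 2012, 55--67.

\bibitem{Gr} L. Gross, \textit{Logarithmic Sobolev inequalities}. Amer. J. Math. \textbf{97} (1975), 1061--1083.

\bibitem{GLWY} C. Gui, T. Li, J. Wei and Z. Ye, \textit{A positive answer to the generalized Chang-Yang conjecture on $\mathbb S^N$}. arXiv:2608.13497.

\bibitem{Ko} T. K\"onig, \textit{Stability for the Sobolev inequality: existence of a minimizer}. arXiv:2211.14185.

\bibitem{Li} E. Lieb, \textit{Sharp constants in the Hardy-Littlewood-Sobolev and related inequalities}. Ann. of Math. \textbf{118} (1983), 349--374.

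\bibitem{LuWe} G. Lu and J. Wei, \textit{On a Sobolev inequality with remainder terms}. Proc. Amer. Math. Soc. \textbf{128} (1999), 75--84.

\bibitem{PWW} J. Peteranderl, J. Wei and Y. Wu, \textit{On K\"onig's non-existence conjecture for the one-dimensional fractional Bianchi-Egnell inequality}. arXiv:2611.20394.

\bibitem{Ta} G. Talenti, \textit{Best constant in Sobolev inequality}. Ann. Mat. Pura Appl. \textbf{110} (1976), 353--372.

\end{thebibliography}
\end{document}
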